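\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\allowdisplaybreaks

\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\EB}{\mathrm{E}_B}
\newcommand{\hE}{\widehat{\mathrm{E}}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\bVar}{\operatorname{\mathbf{Var}}}
\newcommand{\bCov}{\operatorname{\mathbf{Cov}}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\cH}{\mathcal{H}}
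\newcommand{\bH}{\overline{\mathcal{H}}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cN}{\mathcal{N}}

\title[The open KPZ equation at all scales and in all phases]{Fluctuations of the stationary open KPZ equation\\ at all scales and in all phases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\cH$ be the stationary solution of the open KPZ equation on $[0,L]$ with boundary parameters $u,v$. We prove that
\[
\Var\cH(0,t)\asymp t^{1/2}+t^{2/3}+tL^{-1}+tL^{-1/2}+t\max\{0,-u,-v\}
\]
for all $t,L>0$ and all $u,v\in\R$, with universal constants. In particular, in the maximal current phase the variance is of order $t^{2/3}$ whenever $L\gtrsim t^{2/3}\ge1$, as conjectured by Contreras Hip, Das and Zitridis. For $u+v\ge0$ we also prove exponential concentration on the same scale. The proof uses a formula for the fractional moments of the solution tested against a geometric Brownian motion, together with convexity and correlation inequalities.
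\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The model and main results}
Let $L>0$ and $u,v\in\R$, and let $\xi$ be a space-time white noise. The open KPZ equation describes an interface growing over the interval $[0,L]$:
\begin{equation}\label{kpz}
\partial_t\cH=\tfrac12\partial_{xx}\cH+\tfrac12(\partial_x\cH)^2+\xi,\qquad \partial_x\cH(0,t)=u,\quad \partial_x\cH(L,t)=-v .
\end{equation}
Following \cite{CS,Par19}, we take \eqref{kpz} to mean that $\cZ=e^{\cH}$ is the mild solution of the stochastic heat equation (SHE)
\begin{equation}\label{she}
\partial_t\cZ=\tfrac12\partial_{xx}\cZ+\cZ\xi,\qquad \partial_x\cZ(0,t)=(u-\tfrac12)\cZ(0,t),\quad \partial_x\cZ(L,t)=-(v-\tfrac12)\cZ(L,t).
\end{equation}
The profile $h_t:=\cH(\cdot,t)-\cH(0,t)$ is a Markov process with a unique stationary law, which is recalled in Section \ref{sec:stat}. From now on $\cH$ is started from a sample $\Lambda$ of this law, independent of $\xi$.

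The quadrant $u,v\ge0$ is the maximal current phase. Its complement consists of the low and high density phases and the coexistence line $u=v<0$ between them. For fixed $u,v\ge0$ and $L=\lambda t^\alpha$, Contreras Hip, Das and Zitridis \cite[Theorem 1.2]{CDZ} proved that $\Var\cH(0,t)$ is of order $t^{1-\alpha/2}$ when $\alpha<2/3$. At $\alpha=2/3$ they obtained the upper bound for every $\lambda$ and the lower bound for small $\lambda$. They conjectured the order $t^{2/3}$ for all larger $L$, and that the asymptotic variance does not decay with $L$ in the low and high density phases. Our main result settles both questions, with no restriction on any of the four parameters. Put
\begin{equation}\label{scales}
w:=\max\{0,-u,-v\},\qquad \nu:=L^{-1/2}+L^{-1},\qquad \mu_t:=w+\nu+t^{-1/3}+t^{-1/2}.
\end{equation}

\begin{theorem}\label{t:main}
There is a universal constant $C$ such that, for all $t,L>0$ and $u,v\in\R$,
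\[
C^{-1}\,t\mu_t\le\Var\cH(0,t)\le C\,t\mu_t .
\]
\end{theorem}

Since $C$ is universal, the boundary parameters may depend on $t$ and $L$ in any way. For instance they may tend to $+\infty$, or approach the triple point $u=v=0$ at any rate. We single out three special cases.

\begin{corollary}\label{c:main}
\leavevmode
\begin{enumerate}[label=(\alph*),leftmargin=22pt]
\item If $u,v\ge0$ and $L=\lambda t^\alpha$ with $\lambda>0$, $\alpha\ge0$ and $t\ge1$, then
\[
\Var\cH(0,t)\asymp t^{\max\{1-\alpha/2,\ 2/3\}},
\]
with constants depending only on $\lambda$.
\item If $\min\{u,v\}<0$, then $C^{-1}wt\le\Var\cH(0,t)\le C(w+4)t$ for all $t,L\ge1$.
\item For all $L>0$ and $u,v\in\R$, the limit $\sigma_L^2:=\lim_{t\to\infty}t^{-1}\Var\cH(0,t)$ exists and satisfies $C^{-1}(w+\nu)\le\sigma_L^2\le C(w+\nu)$.
\end{enumerate}
\end{corollary}

In the half-plane $u+v\ge0$, which contains the maximal current phase, we can also bound all exponential moments.

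\begin{theorem}\label{t:conc}
There are universal constants $C,c>0$ such that, for all $t,L>0$, $u+v\ge0$ and $\lambda\in\R$,
\begin{equation}\label{mgf}
\log\Ex\exp\big(\lambda(\cH(0,t)-\Ex\cH(0,t))\big)\le Ct\,(\mu_t\lambda^2+|\lambda|^3).
\end{equation}
Consequently, for all $r\ge0$,
\[
\Pr\big(|\cH(0,t)-\Ex\cH(0,t)|\ge r\big)\le2\exp\Big(-c\min\Big\{\frac{r^2}{t\mu_t},\frac{r^{3/2}}{t^{1/2}}\Big\}\Big).
\]
\end{theorem}

By H\"older's inequality, the two theorems together show that for $u+v\ge0$ and every $p>0$ the $p$th absolute central moment of $\cH(0,t)$ is of order $(t\mu_t)^{p/2}$.

\subsection{Context}

\subsubsection*{Bounded domains}
The closest earlier work is \cite{CDZ}, which adapts the method developed by Dunlap, Gu and Komorowski \cite{DGK} for the torus. Both papers write the centered height as a martingale of variance $t\sigma_L^2$ plus a remainder of variance $O(L)$, and then estimate $\sigma_L^2$ through planar Brownian motion in a wedge. Once $L\gg t^{2/3}$ the bound on the remainder exceeds the true variance, so another approach is needed. Barraquand and Le Doussal \cite{BLD25} derived formulas for the large time cumulants at fixed $L$ by methods of theoretical physics. Liao, Yang and Zhang \cite{LYZ} recently constructed the open KPZ fixed point from open TASEP, on the scale corresponding to $L\asymp t^{2/3}$.

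\subsubsection*{Unbounded domains}
On the line, the order $t^{2/3}$ of the stationary variance is due to Bal\'azs, Quastel and Sepp\"al\"ainen \cite{BQS}. Gu and Tao \cite{GT} studied the half-line with Brownian stationary data, which corresponds formally to $v=-u$ and $L=\infty$. For large $t$ they obtained the order $|u|t$ when $|u|\gtrsim t^{-1/3}$, and the upper bound $t^{2/3}$ for smaller $|u|$. These works start from exact variance identities for Brownian initial data. The stationary measure on an interval is Brownian only when $u+v=0$.

\subsection{Proof ideas}
Write $\mu=\mu_t$, and suppose for this discussion that $\mu$ is small. The natural units of height, length and time are then $\mu^{-1}$, $\mu^{-2}$ and $\mu^{-3}$. Theorem \ref{t:main} says that each unit of time adds one squared unit of height to the variance.

\subsubsection*{Fractional moments}
Let $B$ be an independent Brownian motion and $\chi$ a deterministic function. It\^o's formula and Gaussian integration by parts give the time derivative of $\Ex(\int\cZ e^{B+\chi})^s$ in a form where the It\^o correction has cancelled (Proposition \ref{p:drift}). Related cancellations were used by Gu and Quastel \cite{GQ} to prove the invariance of Brownian motion on the line; see \cite{BL} for the interval. For $s=u+v>0$ and $\chi(x)=-vx$ the formula becomes a closed equation, analogous to the identity of Rains \cite{Rai} and Emrah, Janjigian and Sepp\"al\"ainen \cite{EJS} in last passage percolation. We use it with curved $\chi$. Convex $\chi$ give upper bounds and concave $\chi$ give lower bounds.

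\subsubsection*{Upper bound}
The height is a convex function of the noise. A theorem of W.-K. Chen \cite{Che} therefore bounds its variance given $\Lambda$ by a single centered exponential moment, which we take of order $s\asymp\mu$. Chen's theorem has been used in this way for the critical Sherrington--Kirkpatrick model \cite{Sch,YChe}. The variance due to $\Lambda$ is handled by log-concavity when $u+v\ge0$. When $u+v<0$ the increments of $\Lambda$ are positively associated instead. Combined with the martingale of \cite{DGK,CDZ}, this bounds the variance due to $\Lambda$ in terms of the variance due to $\xi$.

\subsubsection*{Lower bound}
Suppose that, at the end of a unit of time, the polymer has a fair chance to be within a few units of length of a wall. We show that the noise in that unit of time then contributes at least $c\mu^{-2}$ to the variance. This suffices unless $w$ is the dominant term of $\mu_t$. In that case the free energy is so large that the polymer must either spend a positive fraction of its time near the walls, or travel a distance of order $\mu t$. In the second case the initial data supplies the variance.

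\subsection{Further questions}
We do not identify limiting constants or limit laws. For $u+v<0$ we prove the variance bound but not \eqref{mgf}, and our argument there uses that the height is observed at an endpoint of the interval.

\subsection*{Outline}
Section \ref{sec:2} contains the drift formula and the estimates on exponential moments and on $\Lambda$ that follow from it. Section \ref{sec:3} reduces the main results to five propositions. Those giving the lower bound are proved in Section \ref{sec:4}, and those giving the upper bound in Section \ref{sec:5}. Standard properties of the open SHE are justified in Appendix \ref{app}.

\section{Exponential moments and the stationary measure}\label{sec:2}

\subsection{Notation and basic properties}
The symbols $\E,\bP,\bVar,\bCov$ refer to the noise alone, and $\Ex,\Pr,\Var,\Cov$ to all the randomness. Constants $C,c>0$ are universal unless a dependence is indicated, and may change from line to line. Integrals without limits are over $[0,L]$. For $\mu\ge\nu$ we set
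\[
\ell=\ell(\mu):=\tfrac12\max\{\mu^{-1},\mu^{-2}\}.
\]
We will use without further comment that
\[
\ell\le L/2,\qquad \mu\ell\ge\tfrac12,\qquad \mu^2\ell\ge\tfrac12,\qquad\text{and}\qquad 2\ell\le\mu t\ \text{ if }\mu\ge\mu_t .
\]

Let $\cZ(x,r;y,t)$ be the propagator of \eqref{she} from $(x,r)$ to $(y,t)$. The solution of \eqref{kpz} with initial data $f$ is
\[
\cH^f(y,t)=\log\cZ^f(y,t),\qquad \cZ^f(y,t)=\int e^{f(x)}\cZ(x,0;y,t)\,dx .
\]
Thus $f\le g+a$ implies $\cH^f\le\cH^g+a$ for any constant $a$. For a bounded function $V$ on $[0,L]$, we write $\cH^{f,V}$ and $\cZ^{f,V}$ for the solutions with $\xi+V$ in place of $\xi$. A bar over $\cH$ means that $t/24$ has been added, as in $\bH^f(y,t)=\cH^f(y,t)+t/24$. The endpoint laws of the polymer of length $t$ rooted at $y$ are
\[
p^f_{y,t}(dx):=\E\Big[\frac{e^{f(x)}\cZ(x,0;y,t)}{\cZ^f(y,t)}\Big]dx,\qquad P_{y,t}:=\Ex\,p^\Lambda_{y,t}.
\]
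By Jensen's inequality, for bounded $f$ and $g$,
\begin{equation}\label{tangent0}
\E\cH^{f+g}(y,t)\ge\E\cH^f(y,t)+\int g\,dp^f_{y,t}.
\end{equation}
We write $f\preceq g$ if $g-f$ is nondecreasing. The next lemma is justified in Appendix \ref{app}.

\begin{lemma}\label{l:basic}
Let $f,g$ be continuous, $V$ bounded, $t>0$ and $y\in[0,L]$.
\begin{enumerate}[label=(\alph*),leftmargin=22pt]
\item\label{b:mom} $\sup_{r\le t}\E\exp(p\|\cH^{f,V}(\cdot,r)\|_\infty)<\infty$ for every $p$.
\item\label{b:sym} $\int\cZ^{f,V}(x,t)e^{g(x)}dx$ and $\int\cZ^{g,V}(x,t)e^{f(x)}dx$ have the same law.
\item\label{b:chen} Let $F=\cH^f(y,t)-\E\cH^f(y,t)$, $s>0$ and $|\lambda|\le s$. Then
\[
\log\E e^{\lambda F}\le\frac{\lambda^2}{s^2}\log\E e^{sF},\qquad \E F^2\le\frac2{s^2}\log\E e^{sF}.
\]
\item\label{b:fkg} The law of $\cH^f(\cdot,t)$ is positively associated for the pointwise order on $C[0,L]$.
\item\label{b:ord} If $f\preceq g$, then $\cH^f(\cdot,t)\preceq\cH^g(\cdot,t)$. Moreover $\int x\,p^f_{y,t}(dx)$ is nondecreasing in $y$.
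\item\label{b:tan} We have
\begin{gather}
\Ex\Big[\cH(y,t)\int_0^t\!\!\int V(x)\,\xi(dx\,dr)\Big]=\int_0^t\!\!\int V\,dP_{y,r}\,dr,\label{chaos}\\
\Ex\cH^{\Lambda+g,V}(y,t)\ge\Ex\cH(y,t)+\int g\,dP_{y,t}+\int_0^t\!\!\int V\,dP_{y,r}\,dr.\label{tangent}
\end{gather}
\end{enumerate}
\end{lemma}

For a functional $F$ of a path started at $0$, we write $\nabla F\in L^2[0,L]$ for its gradient with respect to the increments. That is, the derivative of $F$ in a direction $k$ with $k(0)=0$ is $\int\nabla F(y)k'(y)dy$. We will use the following standard consequence of the Clark--Ocone formula and Girsanov's theorem. Reweight the law of a Brownian motion $B$, with filtration $(\mathcal F_y)$, by $e^{U(B)}$, where $\nabla U$ is bounded. Denote the new expectation by $\hE$. Then
\begin{equation}\label{follmer}
B(x)-\int_0^x\hE[\nabla U(y)\mid\mathcal F_y]\,dy\quad\text{is a Brownian motion under the reweighted law.}
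\end{equation}
The same holds for planar Brownian motion.

\subsection{A drift formula}
Call $\psi\in C^2[0,L]$ \emph{admissible} if it is positive on an interval, zero elsewhere, and has the following behavior at any endpoint of that interval where it vanishes: it equals a smooth positive function times the $k$th power of the distance to the endpoint, with $k\ge4$. Fix such a $\psi$ and a number $s\ge0$. On $\{\psi>0\}$ write $\psi=e^\chi$ and $\theta:=\chi'+s/2$. Terms involving $\chi$ or $\theta$ are understood to vanish off this set.

Let $B$ be a standard Brownian motion with $B(0)=0$, independent of everything else, with expectation $\EB$. Given a positive continuous function $Z$, put
\[
S:=\int Z\psi e^B,\qquad \rho:=\frac{Z\psi e^B}{S},\qquad R(x):=\int_0^x\rho,\qquad \hE[\,\cdot\,]:=\frac{\EB[S^s\,\cdot\,]}{\EB[S^s]},
\]
and define $\Gamma$ by
\begin{equation}\label{Gamma}
\begin{aligned}
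2\Gamma:={}&\frac{s^2-1}{12}+\int\rho\,(\theta^2+\theta')+(1-s)\int\theta'R(1-R)\\
&+\rho(0)\big(\chi'(0)+s-u\big)-\rho(L)\big(\chi'(L)+v\big).
\end{aligned}
\end{equation}

\begin{proposition}\label{p:drift}
Let $f$ be continuous and $V$ bounded, and let $S_r,\rho_r,\Gamma_r$ be the above quantities for $Z=\cZ^{f,V}(\cdot,r)$. Put $g_s(x)=x^s/s$ for $s>0$, and $g_0=\log$. Then
\[
\Ex g_s(S_t)-\Ex g_s(S_0)=\int_0^t\Ex\Big[S_r^s\Big(\Gamma_r+\int V\rho_r\Big)\Big]dr .
\]
\end{proposition}

\begin{proof}
\textbf{Step 1: It\^o's formula.} For $\Psi\in C^2[0,L]$ and $Z=\cZ^{f,V}(\cdot,t)$,
\begin{align*}
d\int Z\Psi=\frac12\Big\{\int Z(\Psi''+2V\Psi)&+Z(0)\big(\Psi'(0)-(u-\tfrac12)\Psi(0)\big)\\
&-Z(L)\big(\Psi'(L)+(v-\tfrac12)\Psi(L)\big)\Big\}dt+\int Z\Psi\,\xi(dx\,dt).
\end{align*}
If $\Psi$ satisfies the boundary conditions in \eqref{she}, this is the weak form of the equation. In general we correct $\Psi$ at $0$ by adding $\alpha\delta j(x/\delta)$, where $\alpha=(u-\frac12)\Psi(0)-\Psi'(0)$ and $j$ is smooth and compactly supported with $j(0)=0$, $j'(0)=1$. We do the same at $L$. Since $Z$ is continuous, $\int Z(x)\delta^{-1}j''(x/\delta)dx\to-Z(0)$ as $\delta\to0$, which produces the boundary terms.

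Extend $B$ to a two-sided Brownian motion. Let $j_\e$ be an even smooth probability density supported in $[-\e,\e]$, and put $B_\e=B*j_\e-(B*j_\e)(0)$. Until Step 3 we define $S$ and $\rho$ with $B_\e$ in place of $B$. Taking $\Psi=\psi e^{B_\e}$, we find that $g_s(S)$ has drift $S^s(\Gamma_\e+\int V\rho)$, where
\begin{align*}
2\Gamma_\e={}&\int\rho\,\big[\chi''+B_\e''+(\chi'+B_\e')^2\big]+(s-1)\int\rho^2\\
&+\rho(0)\big(\chi'(0)+B_\e'(0)-u+\tfrac12\big)-\rho(L)\big(\chi'(L)+B_\e'(L)+v-\tfrac12\big).
\end{align*}
The martingale part has mean zero by Lemma \ref{l:basic}\ref{b:mom}.

\medskip\noindent\textbf{Step 2: Integration by parts in $B$.} Fix $Z$. Let $\omega=j_\e*j_\e$ and $\eta(x)=\int_0^x\omega$. Then $\Var B_\e'(x)=\omega(0)$ and
\[
\Cov(B_\e'(x),B_\e(y))=\eta(x)+\eta(y-x),\qquad \Cov(B_\e''(x),B_\e(y))=\omega(x)-\omega(y-x).
\]
When $B_\e$ is perturbed in a direction $k$, the first two derivatives of $\log(S^s\rho(x))$ are $k(x)+(s-1)\int\rho k$ and $(s-1)\Var_\rho k$. Here $\Var_\rho$ is the variance under the density $\rho$. Put
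\[
A(x):=s\eta(x)+(s-1)\int\rho(y)\eta(y-x)\,dy .
\]
Gaussian integration by parts allows the following replacements inside $\EB[S^s\rho(x)\,\cdot\,]$:
\begin{align*}
B_\e'(x)&\ \longrightarrow\ A(x),\\
B_\e'(x)^2&\ \longrightarrow\ \omega(0)+A(x)^2+(s-1)\Var_\rho\eta(\cdot-x),\\
B_\e''(x)&\ \longrightarrow\ -\omega(0)+s\omega(x)-(s-1)(\omega*\rho)(x).
\end{align*}
The divergent terms $\pm\omega(0)$ cancel. So, inside $\EB[S^s\,\cdot\,]$, we may replace $2\Gamma_\e$ by
\begin{equation}\label{afteribp}
\begin{aligned}
&\int\rho(x)\big[\chi''+(\chi'+A)^2+(s-1)\Var_\rho\eta(\cdot-x)\big]dx+s\int\rho\,\omega+(s-1)\int\rho\,(\rho-\omega*\rho)\\
&\qquad+\rho(0)\big(\chi'(0)+A(0)-u+\tfrac12\big)-\rho(L)\big(\chi'(L)+A(L)+v-\tfrac12\big).
\end{aligned}
\end{equation}

\medskip\noindent\textbf{Step 3: Removing the mollification.} For $\e\le1$, the product of $S^s$ and \eqref{afteribp} is bounded by $C'\exp(C'\|\log Z\|_\infty+C'\sup_{[-1,L+1]}|B|)$, with $C'$ independent of $\e$, $Z$ and $B$. By Lemma \ref{l:basic}\ref{b:mom} we may therefore let $\e\to0$ under all expectations and the time integral. For $x\in(0,L]$,
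\[
A(x)\to\tfrac s2+(s-1)\big(\tfrac12-R(x)\big),\qquad \Var_\rho\eta(\cdot-x)\to R(x)(1-R(x)).
\]
Also $A(0)\to(s-1)/2$, $\int\rho\,\omega\to\rho(0)/2$ and $\int\rho\,(\rho-\omega*\rho)\to0$. This gives the boundary terms in \eqref{Gamma}. Finally, since $R'=\rho$,
\[
\int\rho\,(\tfrac12-R)^2=\frac1{12},\qquad\int\rho R(1-R)=\frac16,\qquad 2\int\rho\,\theta\,(\tfrac12-R)=-\int\theta'R(1-R).
\]
As $(s-1)^2/12+(s-1)/6=(s^2-1)/12$, the limit of \eqref{afteribp} is $2\Gamma$.
\end{proof}

The nonlinear term of \eqref{Gamma} can be bounded uniformly in $Z$.

\begin{lemma}\label{l:key}
Let $g\ge0$ be bounded, let $\kappa\ge0$ be measurable, and let $x_0\in[0,L]$. For every $Z$ and every $s\ge0$,
\[
\hE\Big[\int gR(1-R)-\int\rho\kappa\Big]\le\EB\sup_{x:\,\psi(x)>0}\Big(\int_{x_0}^xg\,dB-\kappa(x)\Big).
\]
\end{lemma}

\begin{proof}
Write $T=1-R$, so that $\nabla\log S=T$, and let $\widehat T(y)=\hE[T(y)\mid\mathcal F_y]$. By \eqref{follmer}, $B^0=B-s\int_0^\cdot\widehat T$ is a Brownian motion under $\hE$. The gradient of $S^s\rho(x)$ at $y$ is $S^s\rho(x)(\ind_{y<x}+(s-1)T(y))$. Gaussian integration by parts for each $x$, followed by integration in $x$, gives
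\[
\hE\int\rho(x)\Big(\int_{x_0}^xg\,dB\Big)dx=\int g(y)\,\hE\big[R(y)T(y)+sT(y)(T(y)-\ind_{y<x_0})\big]dy .
\]
Subtracting the contribution of the drift $s\widehat T$, we obtain
\[
\hE\int\rho(x)\Big(\int_{x_0}^xg\,dB^0\Big)dx=\int g\,\hE\big[RT+s(T-\widehat T)^2\big]\ge\hE\int gRT .
\]
Now subtract $\hE\int\rho\kappa$, and bound the average against $\rho$ by the supremum.
\end{proof}

\subsection{Exponential moments and the growth rate}
Define
\[
J_t(y):=\bH(y,t)-\Lambda(y)=\bH(0,t)+h_t(y)-h_0(y).
\]
The process $t\mapsto J_t(y)$ has stationary increments, and $\Ex J_t(y)=\gamma t$ for a constant $\gamma=\gamma(u,v,L)$ that does not depend on $y$. The reflection $x\mapsto L-x$ exchanges $u$ and $v$, reflects the field $J$, and preserves $\gamma$. We fix a smooth function $\zeta$ with $\zeta=0$ on $(-\infty,0]$, $\zeta=1$ on $[1,\infty)$ and $0\le\zeta'\le2$.

\begin{proposition}\label{p:upexp}
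Let $\mu\ge w+\nu$ and $a\in\R$, and suppose that $f(x)\le a+\mu x$ on $[0,L]$. For all $y\in[0,L]$ and $t>0$,
\[
\mu^{-1}\log\E\exp\big(\mu\bH^f(y,t)\big)\le a+C\mu(\mu t+\ell+y).
\]
Moreover $\gamma\le C(w+\nu)^2$.
\end{proposition}

\begin{proof}
Take $s=\mu$, $\chi(0)=0$ and $\chi'(x)=-2\mu+3\mu\zeta(x/\ell)$. Both boundary terms in \eqref{Gamma} are nonpositive because $u,v\ge-\mu$. We have $|\theta|\le2\mu$ and $0\le\theta'\le6\mu\ell^{-1}\ind_{[0,\ell]}\le12\mu^2$. Lemma \ref{l:key} with $\kappa=0$ gives $\hE\int\theta'R(1-R)\le C\|\theta'\|_{L^2}\le C\mu^2$. Hence $\hE\Gamma\le C\mu^2-1/24$ for every $Z$. By Proposition \ref{p:drift}, for any continuous initial data,
\[
e^{\mu t/24}\,\Ex S_t^\mu\le e^{C\mu^3t}\,\Ex S_0^\mu .
\]
Apply this to initial data $f_n$ such that the $e^{f_n}$ are probability densities converging weakly to $\delta_y$. Since $S_t^\mu$ is convex in $B$, Jensen's inequality and Lemma \ref{l:basic}\ref{b:sym} give
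\[
\Ex S_t^\mu\ge\E\Big(\int\cZ^{f_n}(\cdot,t)e^\chi\Big)^\mu=\E\Big(\int\cZ^\chi(\cdot,t)e^{f_n}\Big)^\mu\longrightarrow\E\,\cZ^\chi(y,t)^\mu,
\]
while $\Ex S_0^\mu\to e^{\mu\chi(y)+\mu^2y/2}$. The first claim follows because $\mu x-3\mu\ell\le\chi(x)\le\mu x$. For the second, take $f=\Lambda$, $a=\|\Lambda\|_\infty$ and $\mu=w+\nu$, use Jensen's inequality, and let $t\to\infty$.
\end{proof}

For lower bounds we use test functions supported in a window. Given $\mu\ge\nu$ and $x_0$, let $k=30\mu\ell/\pi>4$. For $x\in[0,L]$ with $|x-x_0|<\ell/2$, put
\begin{equation}\label{window}
\psi(x)=e^{-(a+s/2)x}\cos^k\frac{\pi(x-x_0)}\ell,\qquad\vartheta(x)=30\mu\tan\frac{\pi(x-x_0)}\ell,
\end{equation}
and let $\psi=0$ elsewhere. Then $\psi$ is admissible and $\theta=-a-\vartheta$.

\begin{lemma}\label{l:window}
Suppose that either
\begin{enumerate}[label=(\roman*),leftmargin=26pt]
\item $a=0$, $0\le s\le1$ and $\ell/2\le x_0\le L-\ell/2$; or
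\item $a=-u\ge0$, $s=0$ and $x_0=0$.
\end{enumerate}
Then, for every $Z$,
\[
\hE\Gamma+\frac1{24}\ge\frac{s^2}{24}+\frac{a^2}2+\frac14\hE\int\rho\vartheta^2-C\mu^2 .
\]
\end{lemma}

\begin{proof}
In both cases the boundary terms of \eqref{Gamma} vanish and $\theta^2\ge a^2+\vartheta^2$. Also $0\le\vartheta'=((30\mu)^2+\vartheta^2)/k\le C\mu^2+\vartheta^2/4$. So it suffices to show that
\[
\hE\Big[\int\vartheta'R(1-R)-\frac14\int\rho\vartheta^2\Big]\le C\mu^2 .
\]
Apply Lemma \ref{l:key} with $\kappa=\vartheta^2/4$ and with $g$ equal to $\vartheta'$ restricted to a compact subinterval of the window containing $x_0$. Since $\kappa$ increases away from $x_0$, the resulting bound is at most $\EB\sup_x(\int_{x_0}^x\vartheta'dB-\vartheta(x)^2/4)$. The restriction can then be removed by monotone convergence.

In the variable $q=|\vartheta(x)|/(30\mu)$, the stochastic integral has quadratic variation $(30\mu)^2(\pi/\ell)(q+q^3/3)$. As $\sqrt{\pi/\ell}\le30\mu$, each side of $x_0$ contributes at most
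\[
(30\mu)^2\,\EB\sup_{q\ge0}\big(|B(q+q^3/3)|-q^2/4\big).
\]
This expectation is finite, by Gaussian tail bounds on dyadic ranges of $q$.
\end{proof}

\begin{proposition}\label{p:lowexp}
Let $\mu\ge\nu$ and $0<s\le1$, and let $I\subset[0,L]$ be a closed interval of length at least $\ell$. For every continuous $f$ and $t>0$,
\begin{equation}\label{lowexp}
\E\exp\Big(s\max_I\big(\bH^f(\cdot,t)-f\big)\Big)\ge\exp\Big(st\Big(\frac{s^2}{24}-C\mu^2\Big)\Big).
\end{equation}
Moreover $\gamma\ge w^2/2-C\nu^2$.
\end{proposition}

\begin{proof}
Use case (i) of Lemma \ref{l:window} with a window inside $I$. By Proposition \ref{p:drift}, $e^{st/24}\Ex S_t^s/\Ex S_0^s$ is at least the right side of \eqref{lowexp}. On the other hand $S_t\le S_0\exp\max_I(\cH^f(\cdot,t)-f)$, and these two factors are independent. This proves \eqref{lowexp}.

With $s=0$ and $f=\Lambda$, Proposition \ref{p:drift} and stationarity give
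\begin{equation}\label{gammaid}
\gamma=\Ex\Gamma+\tfrac1{24}\qquad\text{for }Z=e^\Lambda\text{ and every admissible }\psi .
\end{equation}
Take $\mu=\nu$ in Lemma \ref{l:window}. If $w=0$, use case (i). If $w>0$, we may assume by reflection that $w=-u$, and we use case (ii).
\end{proof}

In particular $|\gamma|\le C\mu^2$ whenever $\mu\ge w+\nu$.

\subsection{The stationary measure}\label{sec:stat}
For $u+v\ge0$ the following description comes from \cite{CK,BLD22,BKWW,Him}. It was conjectured for all parameters in \cite{BLD22} and proved by Dunlap, Gu and Rosati. See \cite{SY} for another proof and \cite{Par22} for uniqueness.

\begin{theorem}[Theorem 1.1 in \cite{DGR}]\label{t:stat}
Let $L>0$ and $u,v\in\R$. Reweight the law of two independent standard Brownian motions $B_1,B_2$ on $[0,L]$ by a density proportional to
\begin{equation}\label{density}
e^{-v(B_1(L)-B_2(L))}\Big(\int e^{B_2-B_1}\Big)^{-u-v}.
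\end{equation}
Under the new law, $\Lambda=B_1$ is stationary for \eqref{kpz}.
\end{theorem}

In particular $\|\Lambda\|_\infty$ has all exponential moments. We can also write
\begin{equation}\label{WX}
\Lambda=W+X,\qquad W=\tfrac12(B_1+B_2),\quad X=\tfrac12(B_1-B_2),
\end{equation}
where $W$ is a Brownian motion of variance $1/2$ per unit length, independent of $X$. Let $m(x)=\Ex\Lambda(x)$.

\begin{lemma}\label{l:stat}
\leavevmode
\begin{enumerate}[label=(\alph*),leftmargin=22pt]
\item\label{s:fan} If $u+v\ge0$, then $m$ is concave and $C^1$, and every Lipschitz, continuously differentiable $F:C[0,L]\to\R$ satisfies
\begin{equation}\label{BG}
\Ex\exp\big(F(\Lambda)-\Ex F(\Lambda)\big)\le\Ex\exp\big(\|\nabla F(\Lambda)\|_{L^2}^2\big).
\end{equation}
\item\label{s:shock} If $u+v<0$, then $m$ is $w$-Lipschitz. Moreover $\Cov(F_1(\Lambda),F_2(\Lambda))\ge0$ whenever $F_1,F_2$ are Lipschitz functions on $\{f\in C[0,L]:f(0)=0\}$ that are nondecreasing for $\preceq$.
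\item\label{s:osc} For all $u,v$, all intervals $I\subset[0,L]$ and all $\lambda\ge0$, with $\osc_I=\sup_I-\inf_I$,
\[
\log\Ex\exp\big(\lambda\osc_I(\Lambda-m)\big)\le C\lambda\big(w|I|+|I|^{1/2}\big)+C\lambda^2|I| .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Q(y)=\int_y^Le^{B_2-B_1}/\int e^{B_2-B_1}$. By \eqref{follmer}, $\Lambda$ is a standard Brownian motion plus the integral of the drift $\Ex[-v+(u+v)Q(y)\mid\mathcal F_y]$. Hence $m'=-v+(u+v)\Ex Q$, which is nonincreasing if $u+v\ge0$. If $u+v<0$, the drift lies in $[u,-v]\subset[-w,w]$. This gives the first claim of \ref{s:shock}, and also \ref{s:osc} in that case.

For the other claims, replace $B_1,B_2$ by their piecewise linear interpolations on a uniform grid. The inequalities below pass to the limit of fine grids by dominated convergence.

If $u+v\ge0$, then \eqref{density} is a log-concave function of the Gaussian increments. By the Bakry--\'Emery criterion \cite{BE}, the reweighted law satisfies the logarithmic Sobolev inequality with the Gaussian constant. This implies \eqref{BG} by \cite[Theorem 2.1]{BG}. Applying \eqref{BG} to linear $F$, we get
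\begin{equation}\label{subg}
\log\Ex\exp\big(\lambda[(\Lambda-m)(y)-(\Lambda-m)(x)]\big)\le\lambda^2|y-x|,\qquad\lambda\in\R .
\end{equation}
Dudley's chaining bound then gives \ref{s:osc}.

If $u+v<0$, write the interpolation of $X$ as $\sum_ix_ie_i$, where the $x_i$ are its increments and the $e_i$ are nondecreasing ramp functions. The derivative $\partial_{x_i}\partial_{x_j}\log\int e^{-2X}$ is four times the covariance of $e_i$ and $e_j$ under the density proportional to $e^{-2X}$, so it is nonnegative. Thus the joint density of the $x_i$ is log-supermodular. The same is true after adjoining the independent increments of $W$. The FKG inequality for densities \cite{KR} gives the second claim of \ref{s:shock}.
\end{proof}

When $u$ is large, $\Lambda$ rises steeply near $0$. To keep the constants independent of $u$, we will often observe the height at the point
\[
z=z(\mu):=\begin{cases}\ell(\mu)&\text{if }u+v\ge0,\\0&\text{if }u+v<0.\end{cases}
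\]
Since $J_t(z)-J_t(0)=h_t(z)-h_0(z)$, \eqref{subg} and the Cauchy--Schwarz inequality give, for all $u,v$,
\begin{equation}\label{move}
\log\Ex e^{\lambda(J_t(z)-J_t(0))}\le4\lambda^2\ell\quad(\lambda\in\R),\qquad\Var\big(J_t(z)-J_t(0)\big)\le8\ell .
\end{equation}

\begin{proposition}\label{p:Theta}
There is a universal $C_0\ge1$ such that, for all $\mu\ge w+\nu$, the random variable
\[
\Theta:=\sup_{x\in[0,L]}\big(\Lambda(x)-\Lambda(z)-C_0\mu x\big)_+
\]
satisfies $\Ex e^{\lambda\Theta}\le e^{C\lambda\mu\ell}$ for $0\le\lambda\le\mu$. In particular $(\Ex\Theta^2)^{1/2}\le C\mu\ell$.
\end{proposition}

\begin{proof}
\textbf{Step 1: The mean profile.} We claim that
\begin{equation}\label{slope}
m(x)-m(z)\le C\mu|x-z|\qquad\text{for all }x\in[0,L].
\end{equation}
For $u+v<0$ this follows from Lemma \ref{l:stat}\ref{s:shock}. Let $u+v\ge0$. By concavity we need $|m'(\ell)|\le C\mu$. It is enough to show $m'(\ell)\le C\mu$, because the reflected bound then gives $m'(\ell)\ge m'(L-\ell)\ge-C\mu$.

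Take $Z=e^\Lambda$, and take $\psi$ from \eqref{window} with $a=s=0$ and $x_0=\ell/2$. By \eqref{gammaid}, Lemma \ref{l:window} and the bound $\gamma\le C\mu^2$, we have $\Ex\int\rho\vartheta^2\le C\mu^2$. Let $\bar x=\Ex\int x\rho(x)dx$. Since $\vartheta^2$ is convex, $\vartheta(\bar x)^2\le C\mu^2$. Hence $\bar x\le(1-3\delta)\ell$ for a universal $\delta\in(0,1/6)$.

Let $I=[(1-2\delta)\ell,(1-\delta)\ell]$ and $O=\max_{[0,\ell]}|\Lambda-m+B|$. Lemma \ref{l:stat}\ref{s:osc} gives $\Ex O\le C\mu\ell$. We have $\chi\le0$ on $(0,\ell)$, $\chi\ge-C\mu\ell$ on $I$, and $-\int\rho\log\rho\le\log\ell$. Therefore
\[
\log(\delta\ell)+\min_Im-C\mu\ell-O\le\log S=\int\rho\,(\Lambda+B+\chi-\log\rho)\le\int\rho\,m+O+\log\ell .
\]
Taking expectations and using the concavity of $m$, we get $\min_Im-m(\bar x)\le C\mu\ell$. Every point of $I$ lies between $\bar x+\delta\ell$ and $\ell$. So $m'(\ell)\le C\mu$, again by concavity.

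\medskip\noindent\textbf{Step 2: The fluctuations.} Let $Y=\sup_x\{(\Lambda-m)(x)-(\Lambda-m)(z)-C_1\mu|x-z|\}\ge0$. Split the supremum according to $n=\lfloor\mu^2|x-z|\rfloor$, and apply Lemma \ref{l:stat}\ref{s:osc} on $\{x:|x-z|\le(n+1)\mu^{-2}\}$. For a large universal $C_1$ this gives
\[
\Ex e^{\mu Y}\le\sum_{n\ge0}e^{-C_1n+C(n+1)}\le C .
\]
By \eqref{slope} and $|x-z|\le x+\ell$, we have $\Theta\le Y+C\mu\ell$ if $C_0$ is large enough. Thus $\Ex e^{\mu\Theta}\le e^{C\mu^2\ell}$, and Jensen's inequality covers smaller $\lambda$.
\end{proof}

\section{Proof of Theorems \ref{t:main} and \ref{t:conc}}\label{sec:3}

Denote the part of the variance that is due to the noise by
\[
\cN_y(t):=\Ex\bVar\cH(y,t)\le\Var J_t(y).
\]
The upper bounds come from the next three propositions, which are proved in Section \ref{sec:5}. In each statement, $\ell$ and $z$ are those associated with $\mu$.

\begin{proposition}\label{p:noise}
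For all $\mu\ge w+\nu$ and $t>0$, we have $\cN_z(t)+\int x\,P_{z,t}(dx)\le C(\mu t+\ell)$.
\end{proposition}

\begin{proposition}\label{p:fan}
If $u+v\ge0$, $\mu\ge\mu_t$ and $|\lambda|\le\mu/4$, then $\log\Ex e^{\lambda(J_t(z)-\gamma t)}\le C\lambda^2\mu t$.
\end{proposition}

\begin{proposition}\label{p:shock}
For all $u,v$, the limit $\sigma_L^2$ exists and equals $\lim_{t\to\infty}\cN_0(t)/t$. If $u+v<0$, then $\Var\cH(0,t)\le3\cN_0(t)+2t\sigma_L^2$ for all $t>0$.
\end{proposition}

The lower bound comes from two further propositions, which are proved in Section \ref{sec:4}.

\begin{proposition}\label{p:local}
For every $M\ge1$ and $\e\in(0,1)$ there is $c(M,\e)>0$ with the following property. Let $\mu\ge\mu_t$ and $y\in[0,L]$. Let $I\subset[0,L]$ be a closed interval containing $0$ or $L$, with $\ell\le|I|\le M\ell$. If $\int_0^tP_{y,r}(I)\,dr\ge\e t$, then $\Var J_t(y)\ge c(M,\e)\mu t$.
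\end{proposition}

\begin{proposition}\label{p:bound}
There are universal constants $K_0\ge1$ and $c_0>0$ such that, if $\mu=\mu_t$ and $w\ge K_0(\mu-w)$, then $\Var J_t(z)\ge c_0\mu t$.
\end{proposition}

From \eqref{scales} one reads off that, for $\mu=\mu_t$ and $K\ge1$,
\begin{equation}\label{regime}
w\ge K(\mu-w)\qquad\Longrightarrow\qquad w\ge\mu/2,\quad\nu\le\mu/K,\quad\ell\le\mu t/K^2 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{t:conc}]
Given $\lambda$, take $\mu=\mu_t+8|\lambda|$ and write
\[
\cH(0,t)-\Ex\cH(0,t)=\big(J_t(z)-\gamma t\big)-\big(J_t(z)-J_t(0)\big).
\]
The Cauchy--Schwarz inequality, Proposition \ref{p:fan} and \eqref{move} bound the left side of \eqref{mgf} by $C\lambda^2\mu t$. The tail bound follows from Markov's inequality with $|\lambda|=c\min\{r/(t\mu_t),(r/t)^{1/2}\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
If $u+v\ge0$, the upper bound follows from \eqref{mgf} by letting $\lambda\to0$. If $u+v<0$, then $z=0$, and Proposition \ref{p:noise} gives $\cN_0(t)\le Ct\mu_t$ for every $t$. Hence $\sigma_L^2\le C(w+\nu)$, and the upper bound follows from Proposition \ref{p:shock}.

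For the lower bound let $\mu=\mu_t$, and fix $K\ge K_0$ with $8/K^2\le c_0/4$. If $w\ge K(\mu-w)$, then Proposition \ref{p:bound}, \eqref{move} and \eqref{regime} give
\[
\sqrt{\Var\cH(0,t)}\ge\sqrt{c_0\mu t}-\sqrt{8\ell}\ge\tfrac12\sqrt{c_0\mu t}.
\]
Otherwise $\mu\le4(K+1)\max\{L^{-1/2},L^{-1},t^{-1/3},t^{-1/2}\}$. Whichever term attains the maximum, it follows that $\min\{L,\mu t\}\le C\ell$. By Lemma \ref{l:basic}\ref{b:ord} and Proposition \ref{p:noise}, for all $r\le t$,
\[
\int x\,P_{0,r}(dx)\le\int x\,P_{z,r}(dx)\le\min\{L,C\mu t\}\le C\ell .
\]
So there is a universal $M\ge1$ such that $I=[0,\min\{L,M\ell\}]$ satisfies $P_{0,r}(I)\ge1/2$ for all $r\le t$. Proposition \ref{p:local} with $y=0$ completes the proof.
\end{proof}

Corollary \ref{c:main} is immediate from Theorem \ref{t:main} and the first assertion of Proposition \ref{p:shock}.

\section{Lower bound for the variance}\label{sec:4}

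\subsection{Proof of Proposition \ref{p:local}}
We first show that, in time $\mu^{-3}$, the noise can lift the whole profile over $I$ above its typical range.

\begin{lemma}\label{l:lift}
There are $b,c_*>0$ and $\mu_*\in(0,1]$, depending only on $M$ and $\e$, with the following property. Let $w+\nu\le\mu\le\mu_*$ and $\tau=\mu^{-3}$, and let $I\subset[0,L]$ be a closed interval containing $0$ or $L$, with $\ell\le|I|\le M\ell$. Put $U^+=\mu\max_IJ_\tau$ and $U^-=\mu\min_IJ_\tau$. Then
\[
\Pr(U^+>b)\le\e/8,\qquad\Pr\big(\bP(U^-\ge b+1)<c_*\big)\le\e/8 .
\]
\end{lemma}

\begin{proof}
By reflection we may assume that $0\in I$, so that $z\in I$. As $\mu\le1$, we have $\ell=\mu^{-2}/2$. Let $a\ge C_0$ and $O=U^+-U^-$. Since $O\le\mu\osc_I(h_\tau-m)+\mu\osc_I(h_0-m)$, Lemma \ref{l:stat}\ref{s:osc} gives
\begin{equation}\label{lift1}
\Ex e^{2aO}\le e^{C(M)a^2}.
\end{equation}
We have $U^-\le\mu J_\tau(z)$ and $\Lambda(x)-\Lambda(z)\le\Theta+a\mu x$. So Proposition \ref{p:upexp}, with $a\mu$ in place of $\mu$, gives
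\begin{equation}\label{lift2}
\E e^{aU^-}\le\exp(a\mu\Theta+Ca^3).
\end{equation}
Also $\Ex[\mu\Theta]\le C$ by Proposition \ref{p:Theta}. Taking $a=C_0$, we see that the positive part of $U^+=O+\mu\Theta+(U^--\mu\Theta)$ has mean at most $C(M)$. Markov's inequality provides $b$.

For any $a\ge C_0$, Markov's inequality also shows that the event
\[
\mathsf G:=\big\{\mu\Theta\le16C/\e,\quad\E e^{2aO}\le16\e^{-1}e^{C(M)a^2}\big\},
\]
which depends only on $\Lambda$, has probability at least $1-\e/8$. Suppose that $a\mu\le1$. On $\mathsf G$, the Cauchy--Schwarz inequality and \eqref{lowexp} with $s=a\mu$ yield
\[
\E e^{2aU^-}\ge\frac{(\E e^{aU^+})^2}{\E e^{2aO}}\ge\exp\Big(\frac{a^3}{12}-C(M,\e)a^2\Big).
\]
Fix $a=a(M,\e)$ so large that the right side is at least $2e^{2a(b+1)}$, and set $\mu_*=1/a$. By \eqref{lift2} with $4a$ in place of $a$, we have $\E e^{4aU^-}\le C(M,\e)$ on $\mathsf G$. The Paley--Zygmund inequality now gives $\bP(U^-\ge b+1)\ge c_*$ on $\mathsf G$.
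\end{proof}

\begin{proof}[Proof of Proposition \ref{p:local}]
Suppose first that $\mu>\mu_*$, so that $|I|\le M/(\mu_*\mu)$. Then \eqref{chaos} with $V=\ind_I$ and the Cauchy--Schwarz inequality give $(\e t)^2\le\cN_y(t)\,t|I|$, which suffices. From now on $\mu\le\mu_*$. Let $\tau=\mu^{-3}\le t$ and $H=\cH(\cdot,\tau)$.

\medskip\noindent\textbf{Step 1: One block of time.} For $r>0$ and bounded $f$, put $F_r(f)=\E\cH^f(y,r)$. This functional is nondecreasing and $1$-Lipschitz. Conditioning on the noise up to time $\tau$ and using stationarity, we get
\begin{equation}\label{block}
\cN_y(r+\tau)=\cN_y(r)+\Ex\bVar F_r(H).
\end{equation}
The same identity with arbitrary $\tau$ shows that $\cN_y$ is nondecreasing.

Suppose that $P_{y,r}(I)\ge\e/2$. Let
\[
\mathsf A=\{U^-\ge b+1\},\qquad\widehat H=H+\ind_I\,\big((b+1)/\mu-J_\tau\big)_+ .
\]
For fixed $\Lambda$, both $\ind_{\mathsf A}$ and $\widehat H$ are nondecreasing functions of $H$. On $\mathsf A$ we have $\widehat H=H$, and on $\{U^+\le b\}$ we have $\widehat H\ge H+\mu^{-1}\ind_I$. By Lemma \ref{l:basic}\ref{b:fkg} and then \eqref{tangent0},
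\begin{align*}
\sqrt{\bVar F_r(H)}\ge\bCov(F_r(H),\ind_{\mathsf A})&=\E[F_r(\widehat H)\ind_{\mathsf A}]-\bP(\mathsf A)\,\E F_r(H)\\
&\ge\bP(\mathsf A)\,\E\big[F_r(\widehat H)-F_r(H)\big]\\
&\ge\mu^{-1}\bP(\mathsf A)\,\E\big[p^H_{y,r}(I)\ind_{\{U^+\le b\}}\big].
\end{align*}
Stationarity gives $\Ex p^H_{y,r}(I)=P_{y,r}(I)\ge\e/2$. So by Lemma \ref{l:lift} the last line has mean at least $c_*\e/(4\mu)$. By \eqref{block} and Jensen's inequality,
\[
\cN_y(r+\tau)-\cN_y(r)\ge(c_*\e/4)^2\mu^{-2}.
\]

\medskip\noindent\textbf{Step 2: Adding the blocks.} By assumption, the set of $r\in[0,t]$ with $P_{y,r}(I)\ge\e/2$ has measure at least $\e t/2$. Therefore
\[
\tau\,\cN_y(2t)\ge\int_t^{t+\tau}\cN_y(r)\,dr\ge\int_0^t\big(\cN_y(r+\tau)-\cN_y(r)\big)dr\ge c(M,\e)\,t\mu^{-2}.
\]
Finally $\cN_y(2t)\le\Var J_{2t}(y)\le4\Var J_t(y)$, because $J(y)$ has stationary increments.
\end{proof}

\subsection{Proof of Proposition \ref{p:bound}}
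Let $I_0=[0,\ell]$, $I_L=[L-\ell,L]$ and $N=I_0\cup I_L$. The next lemma says that a penalty for visiting $N$ removes most of what the polymer gains from attractive walls.

\begin{lemma}\label{l:kill}
There is a universal constant $A$ such that, for $\mu\ge w+\nu$, $V=-A\mu^2\ind_N$, $y\in[0,L]$ and $t>0$, the solution with initial data $0$ satisfies
\[
\E\bH^{0,V}(y,t)\le\mu\ell+\mu^2t/40 .
\]
\end{lemma}

\begin{proof}
Take $s=0$, $\chi(0)=0$ and $\theta(x)=\chi'(x)=\mu\zeta(x/\ell)-\mu\zeta((L-x)/\ell)$. Then $-\mu\ell\le\chi\le0$, and the boundary terms in \eqref{Gamma} are nonpositive. Also $0\le\theta'\le2\mu\ell^{-1}\ind_N$ and $\theta^2+\theta'\le5\mu^2\ind_N$. The process $Y(x)=\int_{L/2}^x\theta'dB$ vanishes off $N$, and $\EB\|Y\|_\infty^2\le C\mu^2/\ell\le C\mu^4$. For $A\ge5$, Lemma \ref{l:key} gives
\begin{align*}
2\,\EB\Big[\Gamma+\int V\rho\Big]+\frac1{12}&\le\EB\Big[\int\theta'R(1-R)-A\mu^2\int_N\rho\Big]\\
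&\le\EB\big(\|Y\|_\infty-A\mu^2\big)_+\le\frac{\EB\|Y\|_\infty^2}{A\mu^2}\le\frac{C\mu^2}A .
\end{align*}
Choose $A$ so that this is at most $\mu^2/20$. By Proposition \ref{p:drift},
\[
\Ex\log S_t+t/24\le\Ex\log S_0+\mu^2t/40 .
\]
Let the initial density tend to $\delta_y$, as in the proof of Proposition \ref{p:upexp}. Convexity in $B$ and Lemma \ref{l:basic}\ref{b:sym} give $\E\bH^{\chi,V}(y,t)\le\chi(y)+\mu^2t/40$. The bounds on $\chi$ finish the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:bound}]
We use \eqref{regime} with $K=K_0$. The constants below do not depend on $K_0$, which is taken large in terms of them. We may assume that $\Var J_t(z)\le\mu t$, as otherwise there is nothing to prove.

\medskip\noindent\textbf{Step 1: A dichotomy.} By Proposition \ref{p:lowexp}, $\Ex J_t(z)=\gamma t\ge\mu^2t/10$. Let $g(x)=-C_0\mu x$, so that $\Lambda+g-\Lambda(z)\le\Theta$. Lemma \ref{l:kill} and Proposition \ref{p:Theta} give
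\[
\Ex\big[\bH^{\Lambda+g,V}(z,t)-\Lambda(z)\big]\le C\mu\ell+\mu^2t/40\le\mu^2t/20 .
\]
Comparing these two bounds by means of \eqref{tangent}, we obtain
\[
C_0\mu\int x\,P_{z,t}(dx)+A\mu^2\int_0^tP_{z,r}(N)\,dr\ge\frac{\mu^2t}{20}.
\]
If the second term is at least $\mu^2t/40$, then Proposition \ref{p:local} applies to $I_0$ or $I_L$ with $M=1$ and $\e=1/(80A)$, and we are done. So we may assume that
\begin{equation}\label{far}
\int x\,P_{z,t}(dx)\ge4c_1\mu t,\qquad c_1:=1/(160C_0).
\end{equation}

\medskip\noindent\textbf{Step 2: The second moment of the endpoint.} Let $q(dx)$ be the probability measure proportional to $e^{\Lambda(x)}\cZ(x,0;z,t)dx$, so that $P_{z,t}=\Ex q$. Let $D=\log\int e^{\mu x}q(dx)$. Markov's inequality gives $q(\mu x>D+r)\le e^{-r}$, and hence $\int x^2q(dx)\le C\mu^{-2}(1+D^2)$. With $f(x)=(C_0+1)\mu x$,
\[
0\le D\le\Theta+\bH^f(z,t)_+-J_t(z).
\]
Each term on the right has $L^2$ norm at most $C\mu^2t$. This follows from Proposition \ref{p:Theta} for the first term and from Proposition \ref{p:upexp} for the second. For the third it follows from $|\gamma|\le C\mu^2$, $\Var J_t(z)\le\mu t$ and $\mu^3t\ge1$. Since $\mu^2t\ge1$, we get $\int x^2P_{z,t}(dx)\le C(\mu t)^2$. By \eqref{far} and the Paley--Zygmund inequality,
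\[
P_{z,t}\big((2c_1\mu t,L]\big)\ge c .
\]

\medskip\noindent\textbf{Step 3: Variance from the initial data.} Put $a=c_1\mu t$. Then $z\le a$ by \eqref{regime}, and $2a\le L$ by \eqref{far}. Gaussian integration by parts in the Brownian motion $W$ of \eqref{WX} gives
\[
\Cov\big(J_t(z),W(2a)-W(a)\big)=\frac12\int_a^{2a}P_{z,t}\big((y,L]\big)\,dy\ge\frac{ca}2 .
\]
Since $\Var(W(2a)-W(a))=a/2$, we conclude that $\Var J_t(z)\ge c^2a/2$.
\end{proof}

\section{Upper bound for the variance}\label{sec:5}

\subsection{Proof of Proposition \ref{p:noise}}
Let $G=\E J_t(z)$, which is a function of $\Lambda$ with mean $\gamma t$. Let $g(x)=\mu x$ and $s=(C_0+1)\mu$. Since $\Lambda(x)+g(x)-\Lambda(z)\le\Theta+sx$, Proposition \ref{p:upexp} with $s$ in place of $\mu$ gives a universal $C_2$ such that
\begin{equation}\label{condexp}
s^{-1}\log\E\exp\Big(s\big(\bH^{\Lambda+g}(z,t)-\Lambda(z)-G\big)\Big)\le\mu\Sigma,\qquad\Sigma:=C_2(\mu t+\ell)+\frac{\Theta-G}\mu .
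\end{equation}
As $g\ge0$, the inequality remains true with $g$ removed. Lemma \ref{l:basic}\ref{b:chen} then gives $\Sigma\ge0$ and
\begin{equation}\label{condconc}
\bVar J_t(z)\le2\Sigma,\qquad\log\E e^{\lambda(J_t(z)-G)}\le\lambda^2\Sigma\quad\text{for }|\lambda|\le\mu .
\end{equation}
Applying Jensen's inequality in \eqref{condexp} and using \eqref{tangent0}, we also find that
\begin{equation}\label{condend}
\int x\,p^\Lambda_{z,t}(dx)\le\Sigma .
\end{equation}
Finally $\Ex\Sigma\le C(\mu t+\ell)$, because $\Ex\Theta\le C\mu\ell$ and $\gamma\ge-C\mu^2$. \qed

\subsection{Proof of Proposition \ref{p:fan}}
We keep the notation of the last proof, and put $\widetilde G=G-\gamma t$ and $\mathcal M(a)=\Ex e^{a(\Sigma+\ell)}$. The latter is finite because $\Sigma$ is a Lipschitz function of $\Lambda$. We have $\nabla G(y)=p^\Lambda_{z,t}((y,L])-\ind_{y<z}$. So, by \eqref{condend},
\[
\|\nabla G\|_{L^2}^2\le\|\nabla G\|_{L^1}=\int|x-z|\,p^\Lambda_{z,t}(dx)\le\Sigma+\ell .
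\]
Hence \eqref{BG} gives
\begin{equation}\label{Gconc}
\Ex e^{\lambda\widetilde G}\le\mathcal M(\lambda^2)\qquad\text{for all }\lambda\in\R .
\end{equation}
On the other hand $\Sigma+\ell\le C\mu t+(\Theta-\widetilde G)/\mu$. For $0\le a\le\mu^2/4$, the Cauchy--Schwarz inequality, Proposition \ref{p:Theta} and \eqref{Gconc} therefore yield
\[
\mathcal M(a)\le e^{Ca\mu t}\big(\Ex e^{2a\Theta/\mu}\big)^{1/2}\big(\Ex e^{-2a\widetilde G/\mu}\big)^{1/2}\le e^{Ca\mu t}\mathcal M(4a^2/\mu^2)^{1/2}\le e^{Ca\mu t}\mathcal M(a)^{1/2}.
\]
Thus $\mathcal M(a)\le e^{Ca\mu t}$ in this range. For $|\lambda|\le\mu/4$, \eqref{condconc} and \eqref{Gconc} now give
\[
\Ex e^{\lambda(J_t(z)-\gamma t)}\le\big(\Ex e^{2\lambda(J_t(z)-G)}\big)^{1/2}\big(\Ex e^{2\lambda\widetilde G}\big)^{1/2}\le\mathcal M(4\lambda^2)\le e^{C\lambda^2\mu t},
\]
as required. \qed

\subsection{Proof of Proposition \ref{p:shock}}
\textbf{Step 1: The martingale.} We recall the decomposition from \cite{DGK} and \cite[Proposition 3.1]{CDZ}, which is valid for all $u,v$. Let $\Lambda'$ be an independent copy of $\Lambda$, and put
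\[
\phi(f):=\Ex_{\Lambda'}\log\int e^{f+\Lambda'} .
\]
This functional is nondecreasing and $1$-Lipschitz, and $\phi(f+a)=\phi(f)+a$ for constants $a$. By Lemma \ref{l:basic}\ref{b:sym} and the stationarity of $\Lambda'$,
\[
\E\phi\big(\bH^f(\cdot,t)\big)=\Ex\log\int\exp\big(f+\bH^{\Lambda'}(\cdot,t)\big)=\phi(f)+\gamma t
\]
for every continuous $f$. So $M_t:=\phi(\bH(\cdot,t))-\phi(\Lambda)-\gamma t$ is a square integrable martingale with stationary increments, and $\E M_t=0$ for every value of $\Lambda$. In particular $\Ex M_t^2=t\,\Ex M_1^2$. Moreover
\begin{equation}\label{decomp}
\bH(0,t)-\gamma t=M_t+\phi(\Lambda)-\phi(h_t).
\end{equation}
The last two terms are bounded in $L^2$ uniformly in $t$. Hence $\Var\cH(0,t)/t$ and $\cN_0(t)/t$ both converge to $\sigma_L^2=\Ex M_1^2$.

\medskip\noindent\textbf{Step 2: Positive association.} Let $u+v<0$. Put $G=\E\bH(0,t)$ and $\Phi=\E\phi(h_t)$. Both are Lipschitz functions of $\Lambda$, and both are nondecreasing for $\preceq$. For $G$ this holds because $f\preceq g$ implies $f\le g$ when $f(0)=g(0)=0$. For $\Phi$ we combine the same fact with Lemma \ref{l:basic}\ref{b:ord}.

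Averaging \eqref{decomp} over the noise gives $\phi(\Lambda)=G+\Phi-\gamma t$. So Lemma \ref{l:stat}\ref{s:shock} implies
\[
\Var\phi(\Lambda)\ge\Var G+\Var\Phi .
\]
On the other hand, by stationarity,
\[
\Var\phi(\Lambda)=\Var\phi(h_t)=\Ex\bVar\phi(h_t)+\Var\Phi .
\]
Comparing the two, and using \eqref{decomp} once more, we get
\[
\Var G\le\Ex\bVar\phi(h_t)\le2t\sigma_L^2+2\cN_0(t).
\]
Since $\Var\cH(0,t)=\Var G+\cN_0(t)$, the proposition follows. \qed

\appendix

\section{Basic properties of the open SHE}\label{app}

We use the standard solution theory of \eqref{she}: existence, continuity and positivity of solutions and propagators, the composition rule, the chaos expansion, positive moment and H\"older estimates, and approximation by spatially smooth noise. See \cite{CS,Par19}, \cite[Section 2]{Par22} and \cite[Appendix A]{CDZ}. The arguments written there for the unit interval apply to any $L$. In this appendix constants may depend on $t,L,u,v$. They serve only to ensure integrability.

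We also use the following theorem of W.-K. Chen.

\begin{theorem}[Theorem 1 in \cite{Che}]\label{t:chen}
Let $g$ be a standard Gaussian vector in $\R^n$. Let $F:\R^n\to\R$ be convex, with $\Ex e^{\lambda F(g)}<\infty$ for all $\lambda>0$. Then $\lambda\mapsto\lambda^{-1}\log\Ex e^{\lambda F(g)}$, with the value $\Ex F(g)$ at $\lambda=0$, is convex on $\R$.
\end{theorem}

Considering slopes of chords from $\lambda=0$, we see that
\begin{equation}\label{chenmono}
\lambda\mapsto\lambda^{-2}\log\Ex e^{\lambda(F-\Ex F)}\quad\text{is nondecreasing on $\R$, with the value $\tfrac12\Var F$ at $0$.}
\end{equation}

\begin{proof}[Proof of Lemma \ref{l:basic}]
Partition $[0,L]\times[0,t]$ into $4^n$ congruent dyadic rectangles $\Delta$. Let $\cZ_n(y)$ be the conditional expectation of $\cZ^{f,V}(y,t)$ given the variables $\xi(\Delta)$. Let $\mathsf M_y$ be the finite measure on continuous paths $\mathsf x$ with $\mathsf x_t=y$ whose transition densities are the Robin heat kernels. Let $T_\Delta(\mathsf x)$ be the time that the graph of $\mathsf x$ spends in $\Delta$. Conditioning averages each kernel of the chaos expansion over products of rectangles, and summing the resulting series gives
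\begin{equation}\label{FK}
\cZ_n(y)=\int\exp\Big(f(\mathsf x_0)+\int_0^tV(\mathsf x_r)dr+\sum_\Delta\frac{\xi(\Delta)T_\Delta-T_\Delta^2/2}{|\Delta|}\Big)\mathsf M_y(d\mathsf x).
\end{equation}
Thus $\log\cZ_n(y)$ is jointly convex, nondecreasing and Lipschitz in $f$, $V$ and the independent Gaussian variables $\xi(\Delta)$. By martingale convergence, $\cZ_n\to\cZ^{f,V}(\cdot,t)$ in $C[0,L]$ almost surely.

\smallskip\noindent\ref{b:mom} By \eqref{FK}, $|\cH^{f,V}-\cH^{0,0}|\le\|f\|_\infty+t\|V\|_\infty$ up to time $t$, so we may take $f=V=0$. The bounds that follow are uniform in $n$, in $y$, and over times in $[0,t]$. We have $\E\cZ_n(y)\ge c$ and $\E\cZ_n(y)^2\le C$. Let $F=\log\cZ_n(y)$ and $d=\log\E e^F-\E F\ge0$. The Paley--Zygmund inequality gives $\bP(F-\E F\ge d-\log2)\ge c$, and \eqref{chenmono} gives $\bVar F\le2d$. By Chebyshev's inequality, $d\le C$. Now \eqref{chenmono} bounds all negative moments of $\cZ_n(y)$, and by Fatou's lemma those of $\cZ^0(y,r)$ for $r\le t$. Together with the H\"older moment estimates, this allows us to apply Kolmogorov's criterion to $\cZ^0(\cdot,r)$ and to its reciprocal. So their suprema have bounded moments of every order.

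\smallskip\noindent\ref{b:sym} Reverse time in the chaos expansion, and use the symmetry of the Robin heat kernel with potential $V$.

\smallskip\noindent\ref{b:chen} Apply \eqref{chenmono} to $\log\cZ_n(y)$ and let $n\to\infty$. Uniform integrability follows from \ref{b:mom} and the conditional Jensen inequality.

\smallskip\noindent\ref{b:fkg} Nondecreasing functions of independent variables are positively associated \cite{EPW}. The covariance inequality passes to the limit for continuous nondecreasing functionals of at most linear growth. It extends by monotone approximation to indicators of closed increasing sets. These are the cases we use.

\smallskip\noindent\ref{b:ord} For spatially smooth noise, the Feynman--Kac weight of a path is the exponential of an additive functional. If $x_1<x_2$ and $y_1<y_2$, a path from $x_1$ to $y_2$ must meet a path from $x_2$ to $y_1$. Exchanging them after their first meeting, as in \cite{KM}, shows that
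\[
\cZ(x_1,0;y_1,t)\,\cZ(x_2,0;y_2,t)\ge\cZ(x_1,0;y_2,t)\,\cZ(x_2,0;y_1,t).
\]
It follows that $\cZ^g/\cZ^f$ is nondecreasing in space whenever $e^{g-f}$ is nondecreasing. This property persists in the white noise limit. For the second claim take $g(x)=f(x)+\lambda x$ and differentiate at $\lambda=0^+$.

\smallskip\noindent\ref{b:tan} The Malliavin derivative of $\cH(y,t)$ at $(x,r)$ is $\cZ^\Lambda(x,r)\cZ(x,r;y,t)/\cZ^\Lambda(y,t)$; see \cite[Section 3.2]{CDZ}. By stationarity, its mean is the density of $P_{y,t-r}$ at $x$. Gaussian integration by parts gives \eqref{chaos}. Next, the function $(a,b)\mapsto\Ex\cH^{\Lambda+ag,bV}(y,t)$ is convex by \eqref{FK}. At the origin its derivative in $a$ is $\int g\,dP_{y,t}$. By the Cameron--Martin formula, its derivative in $b$ is the left side of \eqref{chaos}. The function lies above its tangent plane, which is \eqref{tangent}.
\end{proof}

\end{document}
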